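\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\ee}{\mathbf e}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\T}{\mathbf T}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}
\title{Box-ball systems\\ and\\ the Kardar--Parisi--Zhang exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider the box-ball system with at least two colors and a carrier of finite capacity, started from a uniformly random state. We prove that this deterministic integrable system is superdiffusive, with the Kardar--Parisi--Zhang exponents. In a frame moving at an explicit velocity, the current up to time $t$ has variance asymptotic to $ct^{2/3}$ with $c>0$, and correlations spread over distances $t^{2/3}$. The rescaled height function converges to a self-similar field, which does not depend on the capacities and is determined by its Brownian initial data. The proof rests on a maximum principle for a cylindric version of the Greene invariants of the $P$-symbol.
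\end{abstract}

\section{Introduction}

The box-ball system (BBS) \cite{TS,TM} is a deterministic automaton with solitons. When the balls are colored, a carrier acts on the state by Knuth transformations, and Fukuda \cite{Fu} deduced that the $P$-symbol of the Robinson--Schensted--Knuth correspondence never changes. We ask how the colors are transported when this dynamics runs in equilibrium. Let each box, independently, be empty or hold a ball of one of $n$ colors, with the $n+1$ possibilities equally likely. Let the carrier have capacity $l\ge2$. For every $n\ge2$ we prove the following.
\begin{itemize}
\item In the frame of velocity $l(l+n+1)/(n+2)$, the current of each color up to time $t$ has variance asymptotic to $ct^{2/3}$, with $c>0$. Correlations spread over distances of order $t^{2/3}$.
\item When height, space and time are scaled by $L$, $L^2$ and $L^3$, the fluctuation field converges. The limit does not depend on $l$, and it is a deterministic function of its Brownian initial data.
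\end{itemize}

These are the Kardar--Parisi--Zhang (KPZ) exponents. They have been proved for a number of stochastic particle systems \cite{BS,CG,FS}. They have also been observed numerically in the Heisenberg chain \cite{LZP} and in a classical integrable analogue \cite{KP}, and they are predicted for integrable chains with a continuous nonabelian symmetry \cite{IDGVW}. For such chains there is a divergent lower bound on the diffusion constant \cite{IDMP}, and the exponents are explained heuristically by quasiparticles of large size $k$ and velocity of order $1/k$ \cite{GV}. We are not aware of an earlier proof of these exponents for a deterministic integrable system in equilibrium. Our theorem does not apply to the Heisenberg chain, but its proof is a renormalization argument in the spirit of that heuristic.

Section 2 collects the facts we need about carriers and tableaux. In Section 3 we state the main theorem, together with three propositions on which it depends. The proofs are in Section 4. Section 5 treats boxes of larger capacity and the case of one color, and Section 6 illustrates the mechanism by examples.

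The earlier limit theorems closest to ours are Gaussian. They concern currents and tagged solitons of the one-color BBS \cite{CKST,OSS}, and the Toda lattice \cite{AN}. Soliton lengths in random colored states are studied in \cite{KLO,LLPS}, and their hydrodynamics in \cite{KMP}. We borrow several ideas. The stationarity of product measures and the computation of mean energies by a stationary carrier are as in \cite{CS,KLO}. Paths on a cylinder were related to soliton data in \cite{LPS}, and a diffusive limit of the carrier appears in \cite{LLPS}. Frieden's lift of the combinatorial $R$-matrix \cite{Fr1,Fr2} enters in Proposition \ref{prop:mean}.

\section{Preliminaries}

Put $N=n+1$. The letters $1,\dots,n$ are the colors and the letter $N$ is the vacancy. Letters are read modulo $N$. For a real vector, $|\cdot|$ is the maximum norm, and $\|\cdot\|_p$ is the $L^p$ norm of a random vector, $1\le p<\infty$.

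\subsection{Carrier algorithm}

Let
\[
B_s=\{x\in\Z_{\ge0}^N : x_1+\dots+x_N=s\}.
\]
An element of $B_s$ is the content of a box or carrier of capacity $s$. We also regard it as a tableau with one row. A carrier passing a letter $w$ picks it up, and leaves in its place the first letter in the list $w+1,w+2,\dots,w+N$ that it was holding. This is the rule of \cite{Fu}.

\begin{example}
For $N=3$, the carrier $13$ turns the word $231132$ into $312313$ and leaves as $12$.
\end{example}

\subsection{The $R$-matrix and its lift}

Let $\F=\R((q^{1/N}))$, with the absolute value $\log|f|=-\ord_q f$. Call $f$ \emph{positive} if its leading coefficient is positive. A \emph{lift} of $x\in B_s$ is a vector $\x$ of positive elements with $\ord\x_i=x_i$ and $\prod_i\x_i=q^s$. Define $R(\x,\y)=(\y',\x')$ by
\[
\y'_i=\y_i\frac{\kappa_{i+1}}{\kappa_i},\quad
\x'_i=\x_i\frac{\kappa_i}{\kappa_{i+1}},\quad
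\kappa_i=\sum_{r=0}^{N-1}\y_i\cdots\y_{i+r-1}\,\x_{i+r+1}\cdots\x_{i+N-1}.
\]
This map is an involution and satisfies the Yang--Baxter relation. On orders it induces a bijection $R:B_s\times B_{s'}\to B_{s'}\times B_s$, the combinatorial $R$-matrix. For $s'=1$ this bijection is the carrier rule. See \cite{HHIKTT,Y,Fr2}.

Let $S$ be the permutation matrix with $S_{i+1,i}=1$. For a lift of $x\in B_s$ put
\[
M(\x)=q^{-s/N}\bigl(\diag(\x)+\eta S\bigr),
\]
where $\eta$ is an indeterminate. Then
\begin{equation}\label{eq:flat}
M(\x)M(\y)=M(\y')M(\x'),\qquad \det M(\x)=1-(-\eta)^Nq^{-s}.
\end{equation}

\subsection{Rectangular tableaux}

Let $a,b\ge1$ with $a+b=N$, and let $s\le k$. Write $B_{b,k}$ for the set of tableaux with $b$ rows of length $k$ and entries at most $N$. By Pieri's rule, the product $(T,x)\mapsto T\cdot x$ is a bijection from $B_{b,k}\times B_s$ onto the tableaux of shapes
\begin{equation}\label{eq:pieri}
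(k+s-d,\,k^{b-1},\,d),\qquad 0\le d\le s .
\end{equation}
We write $d=d(T,x)$. The equation $T\cdot x=x'\cdot T'$ defines a bijection $(T,x)\mapsto(x',T')$.

A lift $\T$ of $T$ is a family of positive elements whose orders are the Gelfand--Tsetlin coordinates of $T$, with the row length lifted to $q^k$. Let $M_\lambda(\x)$ be the matrix with diagonal $\x$, subdiagonal entries $1$, upper right entry $\lambda$, and zeros elsewhere. For $\lambda=\eta^N$ it is conjugate to $q^{s/N}M(\x)$ by $\diag(\eta^i)$.

\begin{proposition}[Frieden \cite{Fr1,Fr2}]\label{prop:frieden}
There are $N\times N$ matrices $M_\lambda(\T)$ with the following properties at $\lambda=(-1)^{a-1}q^k$.
\begin{enumerate}
\item Given lifts $\T,\x$, there are lifts $\x',\T'$ of $x',T'$ such that $M_\lambda(\T)M_\lambda(\x)=M_\lambda(\x')M_\lambda(\T')$.
\item $M_\lambda(\T)$ has rank $a$. The maximal minors of its last $a$ rows are nonzero subtraction-free rational functions of $\T$, and the leftmost one is $1$.
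\item The lower left $a\times a$ minor of $M_\lambda(\T)M_\lambda(\x)$ has order $d(T,x)$.
\end{enumerate}
\end{proposition}

\section{Box-ball system}

\subsection{The uniform state}

Fix $l\ge2$. Let the letters $w_m(0)$, $m\in\Z$, be independent and uniform. A carrier of capacity $l$ runs from left to right and turns $w(t)$ into $w(t+1)$. After passing $l$ equal letters it holds only that letter. So its content $C(m,t)\in B_l$ just after box $m$ is almost surely determined by $w(t)$. The law of $w(t)$ does not depend on $t$, as we shall see in Subsection \ref{ss:lattice}.

The \emph{height function} $h(m,t)\in\R^N$ is defined by $h(0,0)=0$ and
\begin{align*}
h_i(m,t)-h_i(m-1,t)&=1_{\{w_m(t)=i\}}-1/N,\\
h_i(m,t)-h_i(m,t+1)&=C_i(m,t)-l/N .
\end{align*}
Thus $-h_i(m,t)$ is the centered net number of letters $i$ that overtake an observer moving from $(0,0)$ to $(m,t)$. Put
\[
v_s=\frac{s(s+N)}{N+1},\qquad v=v_l .
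\]
For $x\in\R$, $\tau\ge0$ and real $L\ge1$, let
\[
H_L(x,\tau)=L^{-1}h\bigl(\lfloor vt+xL^2\rfloor,t\bigr),\qquad
t=\Bigl\lfloor\frac{\tau L^3}{v(l-1)}\Bigr\rfloor .
\]
Let $W$ be a two-sided Brownian motion with covariance $\delta_{ij}/N-1/N^2$.

\begin{theorem}\label{thm:main}
Let $n\ge2$ and $l\ge2$.
\begin{enumerate}
\item For every $p$ there is a constant $C$ such that, for all $m$ and $t\ge0$,
\[
\|h(m,t)\|_p\le C\bigl(|m-vt|^{1/2}+t^{1/3}\bigr).
\]
\item As $L\to\infty$, the finite-dimensional distributions of $H_L$ converge, with all moments, to those of a field $H$. Its law depends only on $n$, and $H(c^2x,c^3\tau)$ has the law of $cH(x,\tau)$ as a field, for every $c>0$.
\item $H(\cdot,0)=W$, and each $H(x,\tau)$ is a measurable function of $W$.
\item The number $\sigma_n^2=\Var H_i(0,1)$ is positive and independent of $i$. Hence
\[
\Var h_i(\lfloor vt\rfloor,t)\sim\sigma_n^2\bigl(v(l-1)\,t\bigr)^{2/3}\qquad(t\to\infty).
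\]
\end{enumerate}
\end{theorem}

By the third statement, the limit has the KPZ exponents but, unlike the KPZ fixed point, it creates no randomness as time passes.

\begin{corollary}\label{cor:two}
Let $\mathcal S(m,t)$ be the covariance of $1_{\{w_m(t)=i\}}$ and $1_{\{w_0(0)=i\}}$, and let $\mathcal V(x)=\Var H_i(x,1)$. For smooth compactly supported $f$,
\[
\lim_{t\to\infty}\sum_m f\Bigl(\frac{m-vt}{(v(l-1)t)^{2/3}}\Bigr)\mathcal S(m,t)=\frac12\int f''(x)\mathcal V(x)\,dx .
\]
The support of the distribution $\mathcal V''$ is not contained in $\{0\}$.
\end{corollary}

\subsection{Carriers of all capacities}\label{ss:lattice}

Let $\mathbb L=\bigoplus_{s\ge1}\Z\ee_s$, ordered coordinatewise. A \emph{labelling} puts an element of $B_s$ on each edge from $A$ to $A+\ee_s$, so that the two increasing paths around each square are related by $R$. By the Yang--Baxter relation, any labels on an increasing path from $Z$ to $Z'$ extend uniquely to the box $[Z,Z']$.

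Since $R$ is bijective, the uniform measures on labellings of boxes are consistent. We obtain a random labelling of $\mathbb L$ in which \emph{the labels along every increasing path are independent and uniform}. Its law is invariant under translations and under cyclic rotation of the letters.

Define $h:\mathbb L\to\R^N$ by $h(0)=0$, with increment $(x_i-s/N)_i$ along an edge labelled $x\in B_s$. The plane spanned by $\ee_1$ and $\ee_l$ is the BBS above, and
\[
h(m,t)=h(m\ee_1-t\ee_l).
\]
The other directions serve as tools.

On any box we can lift the labelling, by lifting the labels on one increasing path and applying $R$. Let $g(A,A')$ be the product of the matrices $M(\x)$ along a path from $A$ to $A'$, with inverses for backward steps. By \eqref{eq:flat} it does not depend on the path. At $\eta=0$ it is diagonal, and its entries have orders $h_i(A')-h_i(A)$.

\subsection{Cylindric Greene invariants}

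For an integer $k\ge1$ and a polynomial $f=\sum f_m\eta^m$, put
\begin{equation}\label{eq:gauss}
|f|_k=\max_m|f_m|\,e^{-mk/N}.
\end{equation}
This extends to a non-archimedean absolute value on $\F(\eta)$. For a matrix $g$, let $|g|_k$ be the largest absolute value of an entry, and put
\[
G^a_k(g)=\log|\wedge^a g|_k,\qquad G_k=(G_k^1,\dots,G_k^{N-1}).
\]
Each $G^a_k$ is subadditive. For products of the matrices $M_0(\x)$, orders of minors give the Greene invariants, and hence the $P$-symbol \cite{NY}. The $G^a_k$ are analogues on a cylinder, with a cost $k$ for each winding.

Call $k$ \emph{admissible} for $A,A'$ if $k>s$ whenever $A_s\ne A'_s$. In that case $|\det g(A,A')|_k=1$, and the entries of $g(A,A')^{\pm1}$ are power series in $\eta$ for which \eqref{eq:gauss} remains valid. With $Z=\min(A,A')$, define
\begin{align*}
\theta_k(A,A')&=G_k(g(Z,A'))-G_k(g(Z,A))\in\R^{N-1},\\
D_k(A,A')&=2|\theta_k(A,A')|+2N^2k .
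\end{align*}
Lemma \ref{lem:paths} below shows that these do not depend on the lift. The first proposition says that the invariants at one scale control all larger scales.

\begin{proposition}[Maximum principle]\label{prop:max}
If $k$ is admissible for $A,A'$, then $\log|g(A,A')^{\pm1}|_k\le D_k(A,A')$ in every lift. Moreover,
\[
|h(A')-h(A)|\le D_k(A,A'),\qquad |\theta_{k'}(A,A')|\le ND_k(A,A')\quad(k'\ge k).
\]
\end{proposition}

For $s<k$, subadditivity allows us to define
\[
\Lambda_k(s)=\lim_{m\to\infty}m^{-1}\E\,G_k(g(0,m\ee_s)).
\]
For a real vector $z=\sum_{s<k}z_s\ee_s$ we put $\Lambda_k(z)=\sum z_s\Lambda_k(s)$.

\begin{proposition}\label{prop:mean}
\begin{enumerate}
\item Uniformly in $s\le k/2$, with $b=N-a$,
\[
\Lambda^a_k(s)=\frac{ab\,v_s}{N}\Bigl(\frac1k-\frac b{k^2}-\frac{(b-a)(s-1)}{(N+2)k^2}\Bigr)+O\Bigl(\frac{s^4}{k^3}\Bigr).
\]
\item There is $k_0$ such that, for each $k\ge k_0$, one can choose capacities $s_1,\dots,s_{N-1}\le k/2$ for which the matrix $(\Lambda^a_k(s_i))$ has an inverse of norm $O(1/k)$.
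\end{enumerate}
\end{proposition}

The expansion singles out two linear forms,
\[
p_2(z)=\sum_s z_sv_s,\qquad p_3(z)=\sum_s z_sv_s(s-1).
\]
Fix $\beta\in(3,4)$ and put
\[
\rho(z)=\max\Bigl\{|p_2(z)|^{1/2},\ |(N-2)p_3(z)|^{1/3},\ \Bigl(\sum_s|z_s|s^\beta\Bigr)^{1/\beta}\Bigr\}.
\]

\begin{proposition}\label{prop:main}
Let $z\in\mathbb L\setminus\{0\}$ have at most three nonzero coordinates. There is an integer $k(z)\le C\rho(z)$, admissible for $0,z$, such that for every $p$
\[
\|h(z)\|_p\le\|D_{k(z)}(0,z)\|_p\le C_p\,\rho(z).
\]
The constants depend only on $N$, $\beta$ and $p$.
\end{proposition}

The three propositions hold for all $N\ge2$.

\section{Proof of the main results}

\subsection{Proof of Proposition \ref{prop:max}}

Consider an increasing path in $\mathbb L$ whose capacities are less than $k$. Let $g$ be its matrix, and let $1\le a<N$. A \emph{trajectory} is a motion of $a$ particles that always occupy distinct sites of $\Z/N\Z$, with one step for each edge of the path. At an edge labelled $x\in B_s$, a particle at $i$ either stays, with weight $s/N-x_i$, or moves to $i-1$, with weight $(s-k)/N$.

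\begin{lemma}\label{lem:paths}
$G^a_k(g)$ is the largest total weight of a trajectory. If $g$ and $g'$ belong to consecutive increasing paths, then
\begin{equation}\label{eq:quasi}
0\le G^a_k(g)+G^a_k(g')-G^a_k(gg')\le2Nk .
\end{equation}
\end{lemma}

\begin{proof}
By the Cauchy--Binet formula, a minor of $g$ is a sum over trajectories with given initial and final sites. Each move from $1$ to $N$ contributes a sign $(-1)^{a-1}$. The number of such moves is determined by the endpoints and the degree in $\eta$. So there is no cancellation within a coefficient, and the first assertion follows.

For \eqref{eq:quasi}, write a configuration as a strictly increasing sequence of integers with $p_{j+a}=p_j+N$. Let $(p_j)$ be the final configuration of an optimal trajectory for $g$. Let $(r_j(m))$ be an optimal trajectory for $g'$, represented so that $0\le p_j-r_j(0)\le2N$. Then
\[
\tilde r_j(m)=\max\{p_j-m,\,r_j(m)\}
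\]
is a trajectory starting at $(p_j)$. Its $j$th particle moves at every step until it meets $r_j$, and then follows $r_j$. The two weights differ only at steps before the meeting at which $r_j$ stays. There are at most $2N$ such steps for each particle, and each loses at most $k/N$.
\end{proof}

In particular, replacing $Z$ by a smaller point in the definition of $\theta_k$ changes it by $O(k)$. Hence, when $k$ is admissible for all three pairs,
\begin{equation}\label{eq:cocycle}
\theta_k(A,A'')=\theta_k(A,A')+\theta_k(A',A'')+O(k).
\end{equation}

The next lemma is an elementary relative of the Morse lemma for Euclidean buildings \cite{KLP}. We omit the index $k$, and put $G^0=G^N=0$ and $\mu_i=G^i-G^{i-1}$.

\begin{lemma}\label{lem:rows}
Let $|\det g|=|\det g'|=1$. Suppose that $\Gamma=gg'$ is diagonal, with $|\Gamma_{11}|\ge\dots\ge|\Gamma_{NN}|$, and that $G^a(g)+G^a(g')\le G^a(\Gamma)+c$ for all $a$. Then the entries in row $i$ of $g$ have absolute value at most $e^{\mu_i(g)+c}$.
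\end{lemma}

\begin{proof}
Column operations over the valuation ring preserve the norms of rows and the numbers $G^a$. Applying them to $g$, and their inverses to $g'$, we may assume that $g$ is upper triangular. We have $g=\Gamma g'^{-1}$ and $G^{N-a}(g'^{-1})=G^a(g')$. The lower right minor of size $N-a$ therefore gives
\[
\sum_{i>a}\log|g_{ii}|\le-G^a(\Gamma)+G^a(g')\le-G^a(g)+c .
\]
So $\sum_{i\le a}\log|g_{ii}|\ge G^a(g)-c$. For $j\ge i$, the minor with rows $1,\dots,i$ and columns $1,\dots,i-1,j$ equals $g_{11}\cdots g_{i-1,i-1}g_{ij}$. It follows that $\log|g_{ij}|\le G^i(g)-G^{i-1}(g)+c$.
\end{proof}

Now let $Z=\min(A,A')$ and $Z'=\max(A,A')$. Put $g_1=g(Z,A)$ and $g_2=g(Z,A')$, so that $U=g(A,A')=g_1^{-1}g_2$. Both $g_1$ and $g_2$ are left factors of $g(Z,Z')$, and \eqref{eq:quasi} applies to both factorizations.

Bring $g(Z,Z')$ to Smith normal form over the valuation ring. This multiplies $g_1$ and $g_2$ on the left by the same matrix, and changes neither $U$ nor any $G^a$. Lemma \ref{lem:rows} now applies to $g_1$ and $g_2$, with $c=2Nk$. By the cofactor formula, column $i$ of $g_1^{-1}$ is bounded by $e^{-\mu_i(g_1)+(N-1)c}$. Hence
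\[
\log|U|_k\le\max_i\bigl(\mu_i(g_2)-\mu_i(g_1)\bigr)+Nc\le D_k(A,A'),
\]
and the same holds for $U^{-1}$.

By \eqref{eq:gauss}, these bounds pass to the constant terms of $U^{\pm1}$, which gives the estimate for $h$. They also pass to $|U^{\pm1}|_{k'}$ for $k'\ge k$. Since $g_2=g_1U$, we obtain $|G^a_{k'}(g_2)-G^a_{k'}(g_1)|\le aD_k(A,A')$. \qed

\subsection{Proof of Proposition \ref{prop:mean}}

\begin{lemma}\label{lem:mean}
For $s<k$ we have $\Lambda^a_k(s)=as/N-\E d$, where the law of $d\in\{0,\dots,s\}$ is proportional to
\[
\binom{d+a-1}{a-1}\binom{s-d+b-1}{b-1}\,\omega(d),
\]
with
\[
\omega(d)=(k+s+b-2d)\prod_{i=1}^{a-1}(k+s+b+i-d)\prod_{i=1}^{b-1}(k+i-d).
\]
\end{lemma}

\begin{proof}
Let $T_0\in B_{b,k}$ and $x_1,x_2,\dots\in B_s$ be independent and uniform. Define $T_j$ by $T_{j-1}\cdot x_j=x_j'\cdot T_j$. By bijectivity, every pair $(T_{j-1},x_j)$ is uniform. So the law of $d_j=d(T_{j-1},x_j)$ is proportional to the number of tableaux of shape \eqref{eq:pieri}. Weyl's dimension formula gives the stated weights.

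Take $\lambda=(-1)^{a-1}q^k$, and let $\pi(\T)$ be the row vector of maximal minors of the last $a$ rows of $M_\lambda(\T)$. These rows span the row space. So Proposition \ref{prop:frieden} gives
\[
\pi(\T_{j-1})\wedge^a\!M_\lambda(\x_j)=c_j\,\pi(\T_j),\qquad \ord c_j=d_j .
\]
The entries of $\pi(\T_j)$ are positive, and their orders are bounded in terms of $k$ and $N$. For this sign of $\lambda$, every trajectory contributes positively to $\wedge^a(M_\lambda(\x_1)\cdots M_\lambda(\x_m))$. Therefore $G^a_k(g(0,m\ee_s))$ differs from $mas/N-\sum_{j\le m}d_j$ by a quantity bounded in $m$.
\end{proof}

Put $\delta=d-as/N$. Without the factor $\omega$, the law of $d$ is beta-binomial. Under that law $\delta$ has mean zero, and its second and third moments are
\[
m_2=\frac{ab\,v_s}{N^2},\qquad m_3=\frac{2\gamma\,m_2}{N+2},\qquad
\text{where }\gamma=\frac{(b-a)(N+2s)}{2N}.
\]
For $s\le k/2$ every factor of $\omega$ is comparable to $k$, and multiplying out gives
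\[
\frac{\omega(d)}{\omega(as/N)}
=1-\Bigl(\frac Nk-\frac{N^2/2+\gamma}{k^2}\Bigr)\delta+\frac{N^2-N-2}{2k^2}\,\delta^2+O\Bigl(\frac{s^3}{k^3}\Bigr).
\]
The beta-binomial mean of this ratio is $1+O(s^2/k^2)$ and is bounded below by a positive constant. Hence
\begin{align*}
\Lambda^a_k(s)&=\frac{Nm_2}{k}-\frac{(N^2/2+\gamma)m_2+(N^2-N-2)m_3/2}{k^2}+O\Bigl(\frac{s^4}{k^3}\Bigr)\\
&=Nm_2\Bigl(\frac1k-\frac1{k^2}\Bigl(\frac N2+\frac{N\gamma}{N+2}\Bigr)\Bigr)+O\Bigl(\frac{s^4}{k^3}\Bigr).
\end{align*}
The inner bracket equals $b+(b-a)(s-1)/(N+2)$. This proves the first statement.

For the second, fix $r\in(0,1/2)$ and let $s=\lfloor rk\rfloor$ with $k\to\infty$. Then $d/s$ converges in law to a variable $u\in[0,1]$ with density proportional to
\[
(1+r-2ru)\,\bigl(u(1+r-ru)\bigr)^{a-1}\bigl((1-u)(1-ru)\bigr)^{b-1}.
\]
So $y=u+ru(1-u)$ has the beta density $f_a(y)\propto y^{a-1}(1-y)^{b-1}$, whose mean is $a/N$. Thus
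\[
k^{-1}\Lambda^a_k(\lfloor rk\rfloor)\longrightarrow\phi_a(r)=r\int_0^1(y-u)f_a(y)\,dy .
\]
For small $r$, Lagrange inversion gives
\[
u-y=\sum_{j\ge1}\frac{(-r)^j}{j!}\,\frac{d^{j-1}}{dy^{j-1}}\bigl(y(1-y)\bigr)^j .
\]
A nontrivial linear combination of $f_1,\dots,f_{N-1}$ is a nonzero polynomial, say of degree $j-1$. Integrating by parts $j-1$ times shows that its integral against the $j$th term of the series is nonzero. So the functions $\phi_a$ are linearly independent. Choose $r_1,\dots,r_{N-1}$ with $\det(\phi_a(r_i))\ne0$, and take $s_i=\lfloor r_ik\rfloor$. \qed

\subsection{Proof of Proposition \ref{prop:main}}

At each scale $k$ we shall replace $z$ by a point reached with carriers of capacity comparable to $k$. The maximum principle will show that this makes little difference at scale $2k$.

\medskip\noindent\emph{Concentration.}
Put $F_k(y)=\theta_k(0,y)-\Lambda_k(y)$. By Lemma \ref{lem:paths}, changing one label of capacity $s$ on an increasing path changes $G^a_k$ by at most $s$. By \eqref{eq:quasi},
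\[
\E\,G_k(g(0,m\ee_s))=m\Lambda_k(s)+O(k).
\]
Suppose that $y\in\mathbb L$ has at most $N+2$ nonzero coordinates, all of capacity less than $k$. The bounded differences inequality then gives
\begin{equation}\label{eq:conc}
\|F_k(y)\|_p\le C\Bigl(k+\Bigl(\sum_s|y_s|s^2\Bigr)^{1/2}\Bigr).
\end{equation}

Fix $\alpha$ with $1/2<\alpha<2/\beta$. For $k\ge k_0$, let $\mathbb L_k$ be the sublattice spanned by the $\ee_{s_i}$ of Proposition \ref{prop:mean}, and put
\[
\Xi_k=1+\sup_{Y\in\mathbb L_k}\frac{|F_k(Y)|+|F_{2k}(Y)|}{k(1+|Y|)^\alpha}.
\]
Bound the $p$th power of the supremum by the sum of the $p$th powers, and use \eqref{eq:conc}. The series $\sum_Y(1+|Y|)^{-p(\alpha-1/2)}$ converges for large $p$. So every moment of $\Xi_k$ is bounded uniformly in $k$.

\medskip\noindent\emph{Passing between scales.}
Let $k'\ge k\ge k_0$, and let $y\in\mathbb L$ involve only capacities at most $k/2$. Apply Proposition \ref{prop:max} to $0$ and $my$, divide by $m$, and let $m\to\infty$. We get $|\Lambda_{k'}(y)|\le2N|\Lambda_k(y)|$. By homogeneity and continuity this holds for real $y$ as well. Since $\Lambda_k$ is onto $\R^{N-1}$, there is a unique linear map $\Pi_{k',k}$ with
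\[
\Lambda_{k'}(y)=\Pi_{k',k}\Lambda_k(y)
\]
for all such $y$. Uniqueness gives $\Pi_{k'',k}=\Pi_{k'',k'}\Pi_{k',k}$.

By Proposition \ref{prop:mean}, every $\xi\in\R^{N-1}$ equals $\Lambda_k(y)$ for some $y\in\R\mathbb L_k$ with $|y|\le C|\xi|/k$. Also $|\Lambda_{k'}(s)|\le Cs^2/k'$ for $s\le k'/2$. Therefore
\begin{equation}\label{eq:contract}
|\Pi_{k',k}\xi|\le C\,\frac{k}{k'}\,|\xi| .
\end{equation}

\medskip\noindent\emph{The recursion.}
Write $\rho=\rho(z)\ge1$. Every capacity occurring in $z$ is at most $\rho$. Put $k_j=2^jk_0$, and let $J$ be the least index with $k_J\ge2\rho$. Let $z^j$ be the part of $z$ with capacities at most $k_j/2$, so that $z^J=z$. Put $f_j=F_{k_j}(z^j)$.

Fix $j\le J$ and write $k=k_j$. The discarded coordinates contribute $O(\rho^\beta k^{2-\beta})$ to $p_2$ and $O(\rho^\beta k^{3-\beta})$ to $p_3$. The remaining ones satisfy $\sum|z_s|s^4\le\rho^\beta k^{4-\beta}$. Since $k\le C\rho$, Proposition \ref{prop:mean} yields
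\begin{equation}\label{eq:drift}
|\Lambda_k(z^j)|\le Ck(\rho/k)^\beta .
\end{equation}
For $N=2$ the form $p_3$ does not enter, because $b-a=0$.

Now let $j<J$. Solving a linear system and rounding, choose a random $Y\in\mathbb L_k$ with
\[
\Lambda_k(Y)=\theta_k(0,z^j)+O(k),\qquad |Y|\le C\bigl(1+|\theta_k(0,z^j)|/k\bigr).
\]
By \eqref{eq:cocycle}, $\theta_k(Y,z^j)=-F_k(Y)+O(k)$. Proposition \ref{prop:max} holds for every labelling and every pair of points, so it gives $|\theta_{2k}(Y,z^j)|\le C(|F_k(Y)|+k)$. Using \eqref{eq:cocycle} again,
\begin{align*}
\theta_{2k}(0,z^j)&=\Lambda_{2k}(Y)+O\bigl(|F_{2k}(Y)|+|F_k(Y)|+k\bigr)\\
&=\Pi_{2k,k}\,\theta_k(0,z^j)+O\bigl(k\,\Xi_k(1+|Y|)^\alpha\bigr).
\end{align*}
To pass from $z^j$ to $z^{j+1}$ we add $\theta_{2k}(z^j,z^{j+1})+O(k)$. By stationarity and \eqref{eq:conc}, this differs from $\Lambda_{2k}(z^{j+1}-z^j)$ by $O(k(\rho/k)^{\beta/2})$ in $L^p$. H\"older's inequality gives
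\[
\|\Xi_k(1+|Y|)^\alpha\|_p\le\|\Xi_k\|_{p/(1-\alpha)}\,\|1+|Y|\|_p^\alpha .
\]
Together with \eqref{eq:drift}, these estimates show that
\[
f_{j+1}=\Pi_{k_{j+1},k_j}f_j+\xi_j,\qquad
\|\xi_j\|_p\le Ck_j\Bigl((\rho/k_j)^{\alpha\beta}+\bigl(\|f_j\|_p/k_j\bigr)^\alpha\Bigr).
\]

Let $X=\max_{j\le J}k_j\|f_j\|_p/\rho^2$, which is finite. By \eqref{eq:conc}, $\|f_0\|_p\le C\rho^{\beta/2}\le C\rho^2$. Solving the recursion and using \eqref{eq:contract}, we find
\[
X\le C+C\sum_{j<J}\Bigl((k_j/\rho)^{2-\alpha\beta}+X^\alpha(k_j/\rho)^{2-2\alpha}\Bigr)\le C'(1+X^\alpha).
\]
Since $\alpha<1$, $X$ is bounded by a constant. With \eqref{eq:drift} this gives $\|\theta_{k_J}(0,z)\|_p\le C\rho$. Take $k(z)=k_J$ and apply Proposition \ref{prop:max}. \qed

\subsection{Proof of Theorem \ref{thm:main}: the scaling limit}

From now on constants may depend on $l$. For $z=m\ee_1-t\ee_l$ we have
\begin{equation}\label{eq:pz}
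p_2(z)=m-vt,\qquad p_3(z)=-v(l-1)t .
\end{equation}
Since $\beta>3$, the first statement of the theorem follows from Proposition \ref{prop:main}.

For the next two statements we replace about $L^3$ small carriers by a bounded number of carriers of capacity $\varepsilon L$. We first describe one such carrier.

Encode a carrier of capacity $\varepsilon>0$ by a nondecreasing sequence $(u_i)_{i\in\Z}$ with $u_{i+N}=u_i+\varepsilon$, its content being $C_i=u_i-u_{i-1}$. Given $u(x_0)$ and a continuous path $f$ in $\R^N$, define for $x\ge x_0$
\begin{equation}\label{eq:lpp}
u_i(x)=\sup\Bigl\{u_j(x_0)+\sum_{r=j}^i\bigl(f_r(y_r)-f_r(y_{r-1})\bigr)\Bigr\}.
\end{equation}
The supremum is over $j\le i$ and $x_0=y_{j-1}\le y_j\le\dots\le y_i=x$. We call such a choice a \emph{route}; it is on level $r$ during $[y_{r-1},y_r]$. Adding the same function to all components of $f$ does not change $C$.

The discrete rule for passing a letter $w$ is $u_i\mapsto\max_{j\le i}(u_j+1_{\{j\equiv w\}})$. Its iterate is \eqref{eq:lpp} at lattice points, with $f$ the linearly interpolated letter counts. Here the break points may be taken to be lattice points, by piecewise linearity.

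\begin{lemma}\label{lem:carrier}
The path $C$ depends continuously on $(\varepsilon,C(x_0),f)$, for uniform convergence on compact sets. There is an open set of paths on $[x_0,x_0+2]$, of positive measure for the increments of $W$, on which $C(x_0+2)$ does not depend on $C(x_0)$.
\end{lemma}

\begin{proof}
Suppose that a route makes $N$ jumps within an interval on which each $f_r$ oscillates by less than $\varepsilon/N$. Delete these jumps and raise the earlier part of the route by $N$ levels. This gains $\varepsilon$ and loses less than $\varepsilon$. So the number of jumps in \eqref{eq:lpp} can be bounded locally uniformly in the data. The supremum is therefore attained and is continuous.

For the second assertion take $x_0=0$. Consider the paths which, after addition of a common linear function, are within $\delta=\varepsilon/(8N)$ of $y\mapsto(4\varepsilon y,0,\dots,0)$. Suppose that a route has $J$ jumps and spends time $\sigma$ on levels congruent to $1$. Its value is within $2\delta(J+1)$ of $u_{i-J}(0)+4\varepsilon\sigma$, and so is at most $u_i(0)+4\varepsilon\sigma+\varepsilon$. Some route with $\sigma=2$ has value at least $u_i(0)+6\varepsilon$. Hence an optimal route has $\sigma>1$, and it visits levels $r\equiv r'\equiv1$ before and after $y=1$.

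If $r<r'$, we could stay on level $r'$ between the two visits and raise the earlier part. This would gain $\varepsilon(r'-r)/N$ and lose at most $2\delta(r'-r+2)$, which is smaller. So an optimal route is on a level congruent to $1$ at $y=1$. Thus $u_i(2)-u_1(1)$ depends only on $f$, for every $i$.
\end{proof}

Fix $\varepsilon\in(0,1)$ and put $K=\lfloor\varepsilon L\rfloor$. For integers $j\ge0$, let
\[
W^j_L(x)=L^{-1}h(xL^2\ee_1-j\ee_K),
\]
interpolated linearly. Each $W^j_L$ is a rescaled random walk with $|W^j_L(0)|\le j\varepsilon$. By Donsker's theorem these paths are tight, and in any subsequential limit each $W^j$ has the increments of $W$ in law.

By the continuity in Lemma \ref{lem:carrier}, $W^j-W^{j+1}+\varepsilon/N$ is a carrier driven by $W^j$. Almost surely, intervals on which the carrier forgets its content occur arbitrarily far to the left. Hence $W^{j+1}=\Phi_\varepsilon(W^j)$, for a measurable map $\Phi_\varepsilon$ that does not depend on the subsequence. We conclude that $(W^j_L)_{j\ge0}$ converges in law to $(\Phi^j_\varepsilon W)_{j\ge0}$. The convergence holds jointly for finitely many $\varepsilon$, because all the limits are functions of $W$.

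Given $(x,\tau)$, let $z$ be the point of $\mathbb L$ used in the definition of $H_L(x,\tau)$. Put
\[
j=\lfloor(N+1)\tau\varepsilon^{-3}\rfloor,\qquad
z'=\lfloor jv_K+xL^2\rfloor\ee_1-j\ee_K .
\]
Then $L^{-1}h(z')$ converges in law, jointly in $(x,\tau)$ and $\varepsilon$, to
\[
H^\varepsilon(x,\tau)=(\Phi_\varepsilon^jW)\Bigl(x+\frac{j\varepsilon^2}{N+1}\Bigr).
\]
The point $z-z'$ involves only the capacities $1,l,K$. As $L\to\infty$, \eqref{eq:pz} gives
\begin{gather*}
p_2(z-z')=O(1),\qquad |p_3(z-z')|\le C\varepsilon^3L^3+o(L^3),\\
\sum_s|z_s-z'_s|s^\beta\le C\tau\varepsilon^{\beta-3}L^\beta+o(L^\beta).
\end{gather*}
By stationarity and Proposition \ref{prop:main},
\[
\limsup_{L\to\infty}\|H_L(x,\tau)-L^{-1}h(z')\|_2\le C_\tau\,\varepsilon^{1-3/\beta}.
\]
Fatou's lemma now shows that $H^\varepsilon(x,\tau)$ is Cauchy in $L^2$ as $\varepsilon\to0$. Call its limit $H(x,\tau)$. It is a function of $W$, and its definition does not involve $l$. The same estimate gives convergence of the finite-dimensional distributions of $H_L$ to those of $H$. Moments converge by the first statement. Self-similarity follows from $H_L(c^2x,c^3\tau)=cH_{cL}(x,\tau)$. This proves the second and third statements.

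\subsection{Proof of Theorem \ref{thm:main}: positivity}

We have $\E H=0$, and by cyclic symmetry all components of $H(0,1)$ have the same law. So it is enough to show that $H(0,1)$ is not almost surely zero. We construct a current that has nonzero mean, but flows only when a large carrier has almost run out of some letter.

Let $K>2l$, and let $A,A'$ lie in the plane spanned by $\ee_1$ and $\ee_l$. Write $C(A)\in B_K$ for the label of the edge from $A$ to $A+\ee_K$, and $\mathbf C(A)$ for its lift. At $\eta_0=-q^{K/N}$, the left kernel of $M(\mathbf C(A))$ is spanned by a positive vector $\varphi(A)$ satisfying
\begin{equation}\label{eq:kernel}
q^{K/N}\varphi_{i+1}(A)=\mathbf C_i(A)\varphi_i(A).
\end{equation}
Let $V=g(A,A')^{-1}$. By \eqref{eq:flat}, $\varphi(A')V(\eta_0)$ is a nonzero multiple of $\varphi(A)$. Therefore
\[
\Theta(A,A')=\frac1N\sum_{i=1}^N\Bigl(\log\bigl|(\varphi(A')V(\eta_0))_i\bigr|-\log|\varphi_i(A')|\Bigr)
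\]
satisfies $\Theta(A,A'')=\Theta(A,A')+\Theta(A',A'')$.

If $A\le A'$, the entries of $V$ are series in $-\eta$ whose nonzero coefficients are positive. So no cancellation occurs in $\Theta(A,A')$, and it depends only on the labels. By additivity this is true for all $A,A'$. By \eqref{eq:kernel}, the numbers $\log|\varphi_i|$ differ from each other by at most $K$. Since $\log|V|_K=G^{N-1}_K(g(A,A'))$, we obtain
\[
\Theta(A,A')=\theta^{N-1}_K(A,A')+O(K),
\]
first for $A\le A'$ and then in general. By stationarity $\E\Theta(0,z)$ is linear in $z$, so it equals $\Lambda^{N-1}_K(z)$.

\begin{lemma}\label{lem:wall}
Let $k\le K$ be admissible for $A,A'$. If $\min_iC_i(A')>3D_k(A,A')$, then $\Theta(A,A')=0$.
\end{lemma}

\begin{proof}
Write $D=D_k(A,A')$, $\varphi=\varphi(A')$ and $V=\sum_{m\ge0}V_m\eta^m$. Each $V_m$ is a diagonal matrix times $S^m$, so
\[
(\varphi V(\eta_0))_i=\sum_{m\ge0}\varphi_{i+m}(V_m)_{i+m,i}\,\eta_0^m .
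\]
Proposition \ref{prop:max} gives $|V_m|\le e^{D+mk/N}$ and $|(V_0)_{ii}|\ge e^{-D}$. For $m\ge1$, \eqref{eq:kernel} gives $|\varphi_{i+m}\eta_0^m|<|\varphi_i|e^{-3mD}$. Since $k\le D$, the term $m=0$ strictly dominates. Hence $N\Theta(A,A')=\log|\det V_0|=0$.
\end{proof}

Put $A_t=\lfloor vt\rfloor\ee_1-t\ee_l$. Let $T$ be large and $K=\lceil C_0T^{1/3}\rceil$, with $C_0$ fixed so that $k(A_T)\le K$. By Proposition \ref{prop:mean} and \eqref{eq:pz},
\[
\E\Theta(0,A_T)=-\frac{(N-1)(N-2)\,v(l-1)}{N(N+2)}\,\frac{T}{K^2}+O(1).
\]
Because $N\ge3$ and $l\ge2$, this has absolute value at least a positive constant times $K$. Propositions \ref{prop:max} and \ref{prop:main} give $\|\Theta(0,A_T)\|_2\le CK$. By the Cauchy--Schwarz inequality, there is $c_0>0$ such that for all large $T$
\[
\Prob\bigl(\Theta(0,A_T)\ne0\bigr)\ge c_0 .
\]

Since $C(0)$ is uniform on $B_K$, we can fix $\delta>0$ so that, for large $T$,
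\[
\Prob\bigl(\min_iC_i(0)\le2\delta K\bigr)\le c_0/4 .
\]
Let $t_j=\lfloor jT/J\rfloor$ for $0\le j\le J$. Let $D^{(j)}$ be $D_k(A_{t_{j-1}},A_{t_j})$ at the scale $k=k(A_{t_j}-A_{t_{j-1}})$. By Proposition \ref{prop:main}, this scale and $\|D^{(j)}\|_6$ are both at most $CKJ^{-1/3}$. So for a sufficiently large fixed $J$, all these scales are at most $K$, and
\[
\Prob\bigl(3D^{(j)}>\delta K\text{ for some }j\bigr)\le\frac{C}{J\delta^6}\le\frac{c_0}4 .
\]

If $\Theta(0,A_T)\ne0$, then Lemma \ref{lem:wall} gives $\min_iC_i(A_{t_j})\le3D^{(j)}$ for some $j$. Consequently, with probability at least $c_0/2$, there is $j\le J$ with $|C(A_{t_j})-C(0)|\ge\delta K$. But
\[
C(A)-C(0)=\bigl(h(A+\ee_K)-h(\ee_K)\bigr)-h(A),
\]
and both terms on the right have the law of $h(A)$. It follows that, for all large $T$,
\[
\sum_{j=1}^J\Prob\bigl(|h(A_{t_j})|\ge\delta K/2\bigr)\ge c_0/4 .
\]
If $H(0,1)$ were zero almost surely, then $t^{-1/3}h(A_t)$ would tend to zero in probability, and this inequality would fail. So $\sigma_n^2>0$. The asymptotic formula follows on taking $L^3=v(l-1)t$. \qed

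\subsection{Proof of Corollary \ref{cor:two}}

By stationarity, $2\mathcal S(m,t)$ is the second difference in $m$ of $\Var h_i(m,t)$. Sum by parts.Theorem \ref{thm:main} and dominated convergence then give the formula.

The process $Z(x)=H_i(x,1)-H_i(x,0)$ is a fixed square-integrable function of $W(x+\cdot)-W(x)$. In particular $\mathcal V(x)\sim\chi|x|$ as $|x|\to\infty$, where $\chi=(N-1)/N^2$. Suppose that $\mathcal V''$ vanishes away from $0$. Since $\mathcal V$ is continuous, $\mathcal V(x)=\mathcal V(0)+\chi|x|$. The covariance of $H_i(x,1)-H_i(0,1)$ and $W_i(x)$ is then
\[
\tfrac12\bigl(\mathcal V(x)+\mathcal V(-x)\bigr)-\mathcal V(0)=\chi|x|,
\]
which is also the variance of each of them. So $Z(x)=Z(0)$ almost surely. By ergodicity of Brownian increments $Z(0)$ is constant, which contradicts $\sigma_n^2>0$. \qed

\section{Generalization of the BBS}

\subsection{Boxes of larger capacity}

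Let every box have capacity $j<l$, with independent contents uniform on $B_j$, and let the carrier act by $R$. A run of $l$ boxes filled with one letter again resets the carrier, so the evolution is almost surely well defined. The height function is $h^{j,l}(m,t)=h(m\ee_j-t\ee_l)$.

\begin{theorem}
Let $n\ge2$ and $1\le j<l$. Put
\[
t=\Bigl\lfloor\frac{\tau L^3}{v_l(l-j)}\Bigr\rfloor,\qquad
m=\Bigl\lfloor\frac{v_lt+xL^2}{v_j}\Bigr\rfloor .
\]
Then $L^{-1}h^{j,l}(m,t)$ converges to the same field $H(x,\tau)$ as in Theorem \ref{thm:main}, in finite-dimensional distributions and with all moments.
\end{theorem}

\begin{proof}
The point $z'=m\ee_j-t\ee_l$ has $p_2(z')=xL^2+O(1)$ and $p_3(z')=-\tau L^3+O(L^2)$. If $z$ is the point used in $H_L(x,\tau)$, then $\rho(z-z')=o(L)$. Apply Proposition \ref{prop:main}.
\end{proof}

\subsection{One color}

The hypothesis $n\ge2$ cannot be removed.

\begin{proposition}
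For $n=1$, $\Var h_i(\lfloor vt\rfloor,t)=O(t^{1/2+\delta})$ for every $\delta>0$.
\end{proposition}

\begin{proof}
For $N=2$ we have $\rho(A_t)=O(t^{1/\beta})$, and $\beta$ may be taken arbitrarily close to $4$.
\end{proof}

\begin{remark}
We have not found a formula for $\sigma_n$ or for the law of $H(0,1)$. Nonuniform densities and the carrier of infinite capacity are not treated here.
\end{remark}

\section{Summary with examples}

\begin{example}
Take two colors and $l=2$, so that $N=3$ and $v=5/2$. Lemma \ref{lem:mean} gives
\[
\Lambda_k(1)=\frac23\Bigl(\frac1{k+2},\ \frac1{k+1}\Bigr),\qquad
\Lambda_k(2)=\frac{(5k+4,\ 5k+11)}{3(k+1)(k+2)} .
\]
In the moving frame the terms of order $1/k$ cancel, and the remaining drift is
\[
t\Bigl(\frac52\Lambda_k(1)-\Lambda_k(2)\Bigr)=\frac{t}{3(k+1)(k+2)}\,(1,-1).
\]
The maximum principle bounds the height by a multiple of $|\theta_k|+k$. The drift $t/k^2$ balances $k$ at $k\asymp t^{1/3}$, and this is the origin of the exponent. Theorem \ref{thm:main} reads
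\[
\Var h_i(\lfloor5t/2\rfloor,t)\sim\sigma_2^2\,(5t/2)^{2/3}.
\]
\end{example}

\begin{example}
For one color, Lemma \ref{lem:mean} gives $\Lambda_k(s)=v_s/(2(k+1))$ exactly. The drift then vanishes in the moving frame at every scale $k>l$, which explains why the fluctuations are smaller.
\end{example}

\end{document}
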